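# The modulation invariant bilinear T(1) theorem for Dini kernels in the full range of exponents

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the T(1) theorem for bilinear singular integrals with a modulation symmetry holds from $L^p\times L^q$ to $L^r$ for all $1<p,q\le\infty$ with $1/2<r<\infty$, as soon as the kernel is Dini continuous. Neither the range nor the Dini condition can be improved.

## 1. Introduction

The T(1) theorem of David and Journé [DJ] decides the boundedness of a singular integral by testing it on bump functions. It was proved for Hölder continuous kernels, and K. Li [Li] has recently shown that Dini continuity is enough.

The basic bilinear operator with a modulation symmetry is the bilinear Hilbert transform, which Lacey and Thiele [LT] bounded into $L^r$ for $r>2/3$. Bényi, Demeter, Nahmod, Thiele, Torres and Villarroya [B] replaced its kernel $1/t$ by a general kernel $K(x,t)$ and proved a T(1) theorem. If $K$ is Hölder continuous of order $\delta$, they obtain the reciprocal exponents
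$$\max(-\delta,-1/2)<\alpha_j<\min(1/2+\delta,1),\qquad \alpha_1+\alpha_2+\alpha_3=1,$$
and they leave open whether this range is optimal.

The later results closest to ours concern kernels independent of $x$. Becker and Durcik [BD] treat such kernels under a logarithmic strengthening of the Dini condition, within the Lacey–Thiele range. Alves and Grafakos [AG], and Cao, Yang, Yuan and Zhao [CYYZ], reach all $r>1/2$ for the symmetric transform ${\rm p.v.}\int f(x-t)g(x+t)\,dt/t$. For general multipliers singular along a line, by contrast, no bound holds below $r=2/3$; see [DP].

Here we obtain all $r>1/2$ for every Dini kernel $K(x,t)$ and all nondegenerate slopes. We also show that the theorem fails for every modulus of continuity that is not Dini.

The proof uses no wave packets, and it borrows several ideas.

- We view the form as a triangular singular integral, as in [KTZ].
- Controlling a triangular trace by a matrix energy under the heat flow is the method of [O]. Energies built from resolvents, and the classification of rows and columns by density, appear in [LLWW].
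- The passage from dense rectangles to Schatten norms comes from [KLM, AFKLM].
- Selection along a tree with finitely many thresholds, and the form of Proposition 3.2, are as in [AG]. Fourth moment estimates play a similar role in [CYYZ].
- The doubly exponential smoothing of the kernel is from [HRT]. Correcting the rough pieces by paraproducts has a linear counterpart in [Li].

None of the theorems of these papers is assumed.

## 2. The main theorem, its sharpness, and an outline

### 2.1. Statement

Fix $\beta\in\mathbb R^3$ with distinct entries, and a unit vector $\gamma$ orthogonal to $\beta$ and to $(1,1,1)$. No entry of $\gamma$ vanishes.

A *modulus* is a nondecreasing subadditive function $\omega$ on $[0,\infty)$ with $\omega(0)=0$ and $\omega(1)=1$. It satisfies $\omega(rs)\le(1+r)\omega(s)$. It is *Dini* if $\sum_{m\ge0}\omega(2^{-m})<\infty$.

**Definition 2.1.** An *$\omega$-form* is a continuous trilinear form $\Lambda$ on $\mathcal S(\mathbb R)^3$ with the following two properties. It is unchanged when each $f_j$ is multiplied by $e^{i\gamma_j\xi x}$, $\xi\in\mathbb R$. Whenever the three supports have empty intersection,
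$$\Lambda(f_1,f_2,f_3)=\iint\prod_{j=1}^3f_j(x+\beta_jt)\,K(x,t)\,dx\,dt,$$
where $|K(x,t)|\lesssim|t|^{-1}$ and
$$|K(x,t)-K(x',t')|\lesssim\frac1{|t|}\,\omega\Big(\frac{\|(x,t)-(x',t')\|}{|t|}\Big)\quad\text{if }\|(x,t)-(x',t')\|\le|t|/2 .$$

Let $T_1,T_2,T_3$ be the bilinear operators dual to $\Lambda$. The *restricted boundedness conditions* of [B] require that
$$\|T_j(\phi_I,\psi_I)\|_2\lesssim|I|^{-1/2},\qquad j=1,2,3, \tag{2.1}$$
for all intervals $I$ and all $L^2$-normalized bump functions $\phi_I,\psi_I$ of some fixed order, adapted to and supported in $I$.

**Theorem 2.2 (Main theorem).** *Let $\omega$ be Dini and let $\Lambda$ be an $\omega$-form. Then (2.1) holds if and only if*
$$\|T_j(f,g)\|_r\lesssim\|f\|_p\|g\|_q,\qquad j=1,2,3, \tag{2.2}$$
*for all $1<p,q\le\infty$ with $1/r=1/p+1/q>0$.*

In the notation above, the range is $\alpha_1,\alpha_2,\alpha_3<1$. Necessity of (2.1) is the case $p=q=4$. Constants may depend on $\beta$; we claim no uniformity in the slopes.

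The theorem applies to all nondegenerate bilinear Hilbert transforms. It also applies to the pseudodifferential operators with symbols $\sigma(x,\xi-\eta)$, $\sigma\in S^0_{1,0}$, for which (2.1) is checked in [B, Section 2.2].

### 2.2. Sharpness

**Theorem 2.3.** *(a) If $\omega$ is not Dini, there is an $\omega$-form satisfying (2.1) for which (2.2) fails for every choice of exponents.*

*(b) For the kernel $1/t$, (2.2) fails if $p=1$, if $q=1$, or if $p=q=\infty$.*

*Proof.* (a) Take a smooth nonzero $\psi\ge0$ supported in $[1,2]$ and put
$$K(t)=e^{it}\sum_{k\ge0}\omega(2^{-k})\,2^{-k}\psi(2^{-k}t).$$
For $|h|\le|t|/2$,
$$|K(t+h)-K(t)|\lesssim\min(1,|h|)\,\omega(1/|t|)/|t|\lesssim\omega(|h/t|)/|t|.$$
As $K$ is bounded, it defines an $\omega$-form.

The $k$th term of $T_j(\phi_I,\psi_I)$ is supported in $CI$ and vanishes unless $2^k\lesssim|I|$. One integration by parts bounds it by $C2^{-k}|I|^{-1}$. This gives (2.1).

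Now let $f,g$ be smooth cutoffs to $[-R,R]$, with $f$ modulated so as to cancel $e^{it}$. Then $|T_j(f,g)|\gtrsim\sum_{2^k\le cR}\omega(2^{-k})$ on $[-R/2,R/2]$, and this sum is unbounded.

(b) As $f$ tends to a Dirac mass, $|T_j(f,g)(x)|$ tends to $c|g(c'x)/x|$. For $g=x^{-1/q}1_{[1,R]}$ the ratio of the two sides of (2.2) grows like $\log R$. For $p=q=\infty$, taking $g=1$ gives the Hilbert transform on $L^\infty$. ∎

### 2.3. Outline

Section 3 reduces Theorem 2.2 to an estimate on trees of intervals. Sections 4 and 5 prove a T(1) estimate for triangular forms in terms of Schatten norms; this is where the Dini condition is spent. Section 6 splits two functions of small density into pieces whose Schatten norms are as small as their densities, and completes the proof.

We write $\langle f\rangle_I$ for an average and $\mathcal M$ for the maximal operator. Indices in $\{1,2,3\}$ are read modulo 3.

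## 3. Reformulations and the BMO condition

From now on $\omega$ is Dini and (2.1) holds. There is a tempered distribution $\mathcal K$ on $\mathbb R^2$, equal to $K$ where $t\ne0$, such that $\Lambda=\langle\mathcal K,\prod f_j(x+\beta_jt)\rangle$. This is shown in [B, Section 3], without using the regularity of $K$.

The numbers $u_j=\gamma_j(x+\beta_jt)$ have sum zero, so we may write $u_j=y_{j+1}-y_{j+2}$. This identifies the $(x,t)$ plane with $\mathcal P=\mathbb R^3/\mathbb R(1,1,1)$. We regard functions on $\mathcal P$ also as functions on $\mathbb R^3$.

The line $t=0$ lifts to the plane $\Sigma=\gamma^\perp$, and after rescaling $t$ we have $t=\gamma\cdot y$. Any two of the $y_v$ are coordinates on $\Sigma$, and on $\Sigma$
$$y_1-y_3=\varrho\,(y_2-y_3),\qquad\varrho=-\gamma_2/\gamma_1 .$$
After dilating its arguments, the form becomes $\langle\mathcal K,f(y_2-y_3)g(y_1-y_3)h(y_1-y_2)\rangle$. The *marginals* of a kernel $\kappa$ on $\mathcal P$ are the functions $\pi_j\kappa(u_j)=\int\kappa\,dy_j$.

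Take a smooth $\chi$ with $1_{[-1,1]}\le\chi\le1_{[-2,2]}$ and set
$$\mathcal K_k=\chi(2^kt)\mathcal K,\qquad K_k=\mathcal K_k-\mathcal K_{k+1},\qquad\Omega_k=2^k(1+2^k|t|)^{-10}.$$
Then $|K_k|\lesssim 2^k$ and $|K_k(z)-K_k(z')|\lesssim2^k\omega(2^k|z-z'|)$.

**Lemma 3.1.** *Let $\varphi$ be a Schwartz function on $\mathcal P$ and $\varphi_l=4^l\varphi(2^l\cdot)$. Then $|\mathcal K_l*\varphi_l|\lesssim\Omega_l$. If $\int\varphi=1$ and $k\le l$, then $|K_k*\varphi_l-K_k|\lesssim\omega(2^{k-l})\Omega_k$. Finally, $\pi_j\mathcal K_0\in{\rm BMO}$ for each $j$.*

*Proof.* Let $\phi$ be an $L^\infty$-normalized bump of high order, supported in a disc of radius $r$ centered on $t=0$. Expanding $\phi$ in a windowed Fourier series in $(u_1,u_2)$ and applying (2.1) gives
$$|\langle\mathcal K,\phi\rangle|\lesssim r. \tag{3.1}$$
A partition of unity along $t=0$ yields the first claim. The second follows from the continuity estimate for $K_k$.

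Let $|I|=2^{-k}\le1$. Choose cutoffs $\phi,\psi$ at scale $|I|$ such that $\phi(u_1)\psi(u_2)=1$ when $u_3\in I$ and $|t|\le2^{1-k}$. On $I$, the marginal $\pi_3\mathcal K_k$ differs from a multiple of $T_3(\phi,\psi)$ by an integral of $K$ over $|t|\approx2^{-k}$, which is bounded. Hence $\langle|\pi_3\mathcal K_k|^2\rangle_I\lesssim1$.

Also $\pi_3\mathcal K_0-\pi_3\mathcal K_k=\sum_{0\le i<k}\pi_3K_i$ has oscillation $\lesssim\sum_i\omega(2^{i-k})\lesssim1$ on $I$. Longer intervals are covered by the case $k=0$. ∎

A *tree* $\mathcal T$ is a finite family of dyadic intervals that has a largest member, its *top*, and contains every dyadic interval between a member and the top. Let $U_l(\mathcal T)$ be the union of its members of length $2^{-l}$.

We call $(f,\mathcal T)$ an *$a$-pair* if $0\le f\le1$ and $\langle f\rangle_I\le a$ for all $I\in\mathcal T$. We then write $f_l=f1_{U_l(\mathcal T)}$. Put
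$$\Lambda_l(f,g,h)=\int_{\mathcal P}K_l\,f(y_2-y_3)\,g(y_1-y_3)\,h(y_1-y_2).$$

**Proposition 3.2.** *Let $0<a,b\le1$. Let $(f,\mathcal T)$ be an $a$-pair and $(g,\mathcal T')$ a $b$-pair, with tops of the same length $\ell$. If $|h|\le1$ and $\epsilon>0$, then*
$$\Big|\sum_l\Lambda_l(f_l,g_l,h)\Big|\lesssim_\epsilon(ab)^{1-\epsilon}\ell .$$

*Proof of Theorem 2.2, assuming Proposition 3.2.* Let $E_1,E_2,E_3$ have finite positive measure, and put $A=|E_1|/|E_3|$ and $B=|E_2|/|E_3|$. Let $E_3'$ consist of those $z\in E_3$ for which
$$\mathcal M1_{E_1}(y_2-y_3)\le CA,\qquad\mathcal M1_{E_2}(y_1-y_3)\le CB$$
at the points of $\Sigma$ with $y_1-y_2=z$. For $C$ large, $|E_3'|\ge|E_3|/2$. We claim that, for $0<\epsilon<1/2$,
$$|\Lambda(f,g,h)|\lesssim(AB)^{1-\epsilon}|E_3|\qquad\text{if }|f|\le1_{E_1},\ |g|\le1_{E_2},\ |h|\le1_{E_3'}. \tag{3.2}$$
By multilinear Marcinkiewicz interpolation ([MTT, Section 3], [Th, Chapter 3]), a form satisfying (3.2) for all small $\epsilon$ and all permutations of its arguments satisfies (2.2).

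We first prove (3.2) for the truncations $\sum_{k\le l<k'}\Lambda_l$, with $f,g\ge0$. For dyadic $a\le1$, collect the dyadic intervals of the relevant lengths for which the largest average of $1_{E_1}$ over an ancestor of length at most $2^{-k}$ lies in $(a/2,a]$. An interval counts as its own ancestor. These intervals form trees with disjoint tops of total length at most $2|E_1|/a$. By the choice of $E_3'$, they contribute only if $a\lesssim A$. Do the same for $E_2$, with a parameter $b\lesssim B$.

Given two such trees, cut the one with the longer top into subtrees whose tops are as long as the shorter top. Two tops $I,J$ of equal length interact only if ${\rm dist}(\varrho I,J)\lesssim|I|$. In each interacting pair, one member is an original top. It lies in a fixed dilate of an original top of the other family, after applying $\varrho^{\pm1}$. So the total length of these pairs is $\lesssim\min(|E_1|/a,|E_2|/b)$. Proposition 3.2 now gives the bound
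$$\sum_{a\lesssim A,\ b\lesssim B}(ab)^{1-\epsilon}\Big(\frac{|E_1||E_2|}{ab}\Big)^{1/2}\lesssim(AB)^{1-\epsilon}|E_3| .$$
By interpolation, the truncations are uniformly bounded on $L^3\times L^3\times L^3$.

By (3.1) and a partition of unity, $\langle\mathcal K_{k'},F\rangle=\int_{t=0}b_{k'}F+o(1)$ for Schwartz functions $F$, where $|b_{k'}|\lesssim1$. Passing to a weak$^*$ limit, $\Lambda$ is a limit of truncations plus a form $\int_{t=0}b_\infty\,fgh$ with $b_\infty$ bounded. This identity extends to $L^3\times L^3\times L^3$. The last form is $\lesssim\min(1,A)\min(1,B)|E_3|$, by the choice of $E_3'$. Thus (3.2) holds for $\Lambda$. ∎

## 4. Matrix estimates

Applied to an operator, $\|\cdot\|_q$ denotes the Schatten norm.

### 4.1. The triangular estimate

Fix a dyadic unit cube in $\mathbb R^3$. A *system* $\mathcal W$ consists of three bounded weights $\rho_v(y_v)\ge0$, supported on the sides of the cube, and three bounded kernels $A_v(y_{v+1},y_{v+2})$. Its integrand is $F=\prod_v\rho_vA_v$. Let $A_v^{IJ}$ be the operator with kernel $A_v$ from $L^2(J,\rho_{v+2}/|J|)$ to $L^2(I,\rho_{v+1}/|I|)$.

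**Definition 4.1.** Let $N\ge2$, $V\ge1$ and $0<\varsigma_1,\varsigma_2\le1$. A *flow* is a sequence of systems $\mathcal W_l$, whose weights vanish for $l<0$ and for large $l$, with these properties.

1. For dyadic $I,J$ of length $2^{-l}$, the system $\mathcal W_l$ satisfies $\|A_3^{IJ}\|_2\le1$. For $v=1,2$ it satisfies $\|A_v^{IJ}\|_4\le\varsigma_v$ and $\|A_v^{IJ}\|_2\le N$.
2. For $l\ge1$, the weights of $\mathcal W_l$ arise from those of $\mathcal W_{l-1}$ by deleting dyadic intervals of length $2^{-l}$.
3. $A_3$ does not depend on $l$. For $v=1,2$ and $l\ge1$, the kernel $A_v$ changes at step $l$ only on dyadic squares of side $2^{-l}$. The total area of these squares, over all $l$, is at most $V\varsigma_v^{-2}$.

**Proposition 4.2.** *For a flow with integrands $F_l$,*
$$\Big|\sum_l\int_{\mathbb R^3}K_lF_l\Big|\lesssim V\log N+\mathcal R,$$
*where*
$$\mathcal R=\sum_lr_l,\qquad r_l=\sup_{0\le k\le l}\int|F_l-F_{l-1}|\,\Omega_k .$$

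The proof ends in Section 5.

### 4.2. Energies and a trace inequality

For a positive trace class operator $T$, let $\Phi(T)={\rm tr}(T-\log(1+T))$. Its gradient is $P=T(1+T)^{-1}$, which is operator monotone in $T$, and
$$\|P\|_2^2\lesssim\Phi(T)\le\min({\rm tr}\,T,{\rm tr}\,T^2).$$
Its Hessian
$$\Phi''_T[X]=\|(1+T)^{-1/2}X(1+T)^{-1/2}\|_2^2$$
is nonnegative and decreases as $T$ increases.

With $T_\theta=(1-\theta)T_0+\theta T_1$, the Jensen gap is
$$\mathcal J(T_0,T_1):=\frac{\Phi(T_0)+\Phi(T_1)}2-\Phi(T_{1/2})=\frac12\int_0^1\min(\theta,1-\theta)\,\Phi''_{T_\theta}[T_1-T_0]\,d\theta .$$
Since $T_\theta\le2T_{1/2}$,
$$\Phi''_{T_{1/2}}[T_1-T_0]\lesssim\mathcal J(T_0,T_1). \tag{4.1}$$
The formula also gives $\mathcal J(T_0+U_0,T_1+U_1)\le2\mathcal J(T_0,T_1)+2\mathcal J(U_0,U_1)$. Using this a second time with $U_0,U_1$ exchanged, we get
$$\begin{aligned}&|\Phi(T_0+U_0)+\Phi(T_1+U_1)-\Phi(T_0+U_1)-\Phi(T_1+U_0)|\\&\qquad\le4\mathcal J(T_0,T_1)+4\mathcal J(U_0,U_1).\end{aligned} \tag{4.2}$$

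Fix a system and a triple $\nu$ of probability densities. Let $\mathcal H_v=L^2(\rho_v\nu_v)$, so that $A_v:\mathcal H_{v+2}\to\mathcal H_{v+1}$. For $n=1,2,4,\dots$ put
$$\alpha_1=\alpha_2=\min(n^{-1/4},Nn^{-1/2}),\qquad\alpha_3=n^{-1/2},\qquad c_n=\alpha_1\alpha_2\alpha_3 .$$
Then $\sum_nnc_n\lesssim\log N$. Suppressing $n$, define
$$W_v=\Big(\frac{A_{v+2}}{\alpha_{v+2}},\frac{A_{v+1}^*}{\alpha_{v+1}}\Big):\mathcal H_{v+1}\oplus\mathcal H_{v+2}\to\mathcal H_v,$$
$$T_v=W_vW_v^*,\qquad S_v=W_v^*W_v,\qquad P_v=T_v(1+T_v)^{-1}.$$
In Sections 4 and 5, $T_v$ always denotes this operator. The *vertex* and *edge energies* are
$$E_v(\nu)=\sum_nc_n\Phi(T_v)=\sum_nc_n\Phi(S_v),\qquad E_v'(\nu)=\sum_nc_n\Phi(A_vA_v^*/\alpha_v^2).$$
The operator $S_v$ is linear in $\nu_v$. The operator $T_v$ is the sum of a term linear in $\nu_{v+1}$ and a term linear in $\nu_{v+2}$. So all six energies are convex in each density.

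**Lemma 4.3.** *Suppose the $A_v$ have operator norms $O(1)$. Let $Z_v(y_v)$ be real with $|Z_v|\le1$, and let $D_v=\sum_nc_n\|P_v^{1/2}Z_vP_v^{1/2}\|_2^2$. Then*
$$\Big|\int F\prod_vZ_v\nu_v\Big|\lesssim\sum_{v<w}\sqrt{D_vD_w}.$$

*Proof.* The integral equals ${\rm tr}(Z_1A_3Z_2A_1Z_3A_2)$. Let $A_v^{[1]}=A_v$. For $n\ge2$, let $A_v^{[n]}$ be the part of the singular value decomposition of $A_v$ with singular values at most $\alpha_v(n)$.

Telescope the trace in $n$. The step from $n$ to $2n$ gives three terms. Each has one factor $A_v^{[n]}-A_v^{[2n]}$ and two factors of the form $A_w^{[n]}$ or $A_w^{[2n]}$.

We have $A_vA_v^*/\alpha_v^2\le T_{v+1}$ and $A_v^*A_v/\alpha_v^2\le T_{v+2}$. By operator monotonicity, $A_v^{[n]}$ and $A_v^{[2n]}$ can each be written both as $\alpha_vP_{v+1}^{1/2}U$ and as $\alpha_vUP_{v+2}^{1/2}$. Here $U$ denotes various operators of norm $O(1)$. The difference has all its nonzero singular values comparable to $\alpha_v$, so it has the form $\alpha_vP_{v+1}^{1/2}UP_{v+2}^{1/2}$.

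The term containing the difference for $v=3$ is therefore
$$c_n\,{\rm tr}\big(P_1^{1/2}Z_1P_1^{1/2}\,U\,P_2^{1/2}Z_2P_2^{1/2}\,UZ_3U\big).$$
The other two are similar. Apply Cauchy–Schwarz to the trace, and then to the sum over $n$. ∎

We record three facts about $D_v$.

- If $Z_v=1$, then $D_v\lesssim E_v$.
- If the other two densities are replaced by densities that dominate them up to a constant, then $D_v$ decreases by at most a constant factor.
- Suppose $\nu=(\nu^0+\nu^1)/2$ and $Z_v\nu_v=(\nu_v^0-\nu_v^1)/2$. Let $\mathsf J_v$ be the Jensen gap of $E_v$ between $\nu_v^0$ and $\nu_v^1$, the other two densities being those of $\nu$. Since $\|P_v^{1/2}Z_vP_v^{1/2}\|_2^2=\Phi''_{S_v}[W_v^*Z_vW_v]$, (4.1) gives $D_v\lesssim\mathsf J_v$.

### 4.3. The heat flow

Let $G_l$ be the centered Gaussian of variance $s=4^{-l}$, for real $l$. A *base* $\lambda$ is a triple of compactly supported probability measures, each possibly convolved with a Gaussian. Write $\nu^p=(\nu_v(\cdot-p_v))_v$.

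For $\nu=(G_l*\lambda)^p$, each of the six energies $E$ satisfies
$$2\partial_sE=\Delta_pE-\sum_wH_w(E). \tag{4.3}$$
Here $H_w(E)\ge0$ is the second derivative of $E$ in the variable $\nu_w$, in the direction $\nu_w'$. The series may be differentiated termwise, since the derivatives involved are $O(n)$. All these quantities decay rapidly on $\Sigma$.

By Cauchy–Schwarz and the monotonicity of $\Phi''$,
$$|\partial_{v+1}\partial_{v+2}E_v|\le H_{v+1}(E'_{v+2})+H_{v+2}(E'_{v+1}). \tag{4.4}$$
Let $H$ be the sum of all the $H_w(E)$. For a constant $C_0$, define
$$\mathcal E(\nu)=\int_\Sigma\sum_v(E_v+C_0E_v')(\nu^p)\,dp,\qquad\mathcal E_l^\lambda=\mathcal E(G_l*\lambda).$$

The integral $\int_\Sigma E(\nu^{p+\tau})\,dp$ is a function $\phi(\gamma\cdot\tau)$. Hence $\int_\Sigma\partial_w\partial_{w'}E=\gamma_w\gamma_{w'}\phi''(0)$. For an edge energy, $\phi$ is constant. For a vertex energy, (4.4) bounds $\phi''(0)$, and with it $\int_\Sigma\Delta E$, by the edge terms in $\int_\Sigma H$. Fixing $C_0$ large, we obtain from (4.3)
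$$-\partial_s\mathcal E^\lambda_l\approx\int_\Sigma H . \tag{4.5}$$
So $\mathcal E_l^\lambda$ increases with $l$, and its increments dominate those of each integrated edge energy.

Call a triple $\mu$ *$(k,l)$-admissible* if each $\mu_v$ is a Gaussian of variance in $[4^{-l},4^{-k}]$ convolved with a probability measure on $[-2^{-k},2^{-k}]$. Let $\check\mu$ be its reflection. The constant in the next lemma does not depend on $l-k$, which is what allows Dini kernels.

**Lemma 4.4.** *There is a constant $C_1$ such that, for $l\ge k+1$ and $(k,l)$-admissible $\mu$,*
$$|\mathcal E(\mu*\lambda)+\mathcal E(\check\mu*\lambda)-2\mathcal E_l^\lambda|\lesssim\mathcal E_l^\lambda-\mathcal E_{k-C_1}^\lambda=:\Gamma .$$

*Proof.* Write $\mathcal E[\sigma]=\mathcal E(G_l*\sigma*\lambda)$.

*Edges.* Let $e[\sigma]$ be an integrated edge energy, with $\sigma$ inserted at only one of its two vertices. It is convex and translation invariant, so $e[\sigma*\sigma']\le e[\sigma]\le e[\delta_0]$.

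Let $\Theta$ be the Gaussian with $G_l*\Theta=G_{k-C_1}$. Smoothing also at the other vertex and using (4.5), we find $e[\delta_0]-e[\Theta]\lesssim\Gamma$. If $\varepsilon\sigma\le\Theta$, convexity gives $e[\Theta]\le\varepsilon e[\sigma]+(1-\varepsilon)e[\delta_0]$. Hence $e[\delta_0]-e[\sigma]\lesssim\Gamma/\varepsilon$. Taking $\sigma=G_k*\frac12(\delta_0+\delta_\tau)$ gives
$$j(\tau):=e[\delta_0]-e[\tfrac12(\delta_0+\delta_\tau)]\lesssim\exp(4^{k-C_1}\tau^2)\,\Gamma .$$

*Upper bound.* For the vertex energy $E_3$, the second difference $\phi(t)+\phi(-t)-2\phi(0)$ is the integral of a mixed difference. In it, $\nu_1$ is shifted by $t/\gamma_1$ and $\nu_2$ by $-t/\gamma_2$. By (4.2), it is $\lesssim j(t/\gamma_1)+j(-t/\gamma_2)$, for the two edges concerned. The other vertices are treated in the same way. Jensen's inequality in each variable now gives
$$\mathcal E[\sigma]+\mathcal E[\check\sigma]-2\mathcal E_l^\lambda\lesssim\Gamma\int\exp(C4^{k-C_1}|\tau|^2)\,d\sigma_1d\sigma_2d\sigma_3 .$$
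For $C_1$ large, the right side is $O(\Gamma)$ when $\mu=G_l*\sigma$. It is also $O(\Gamma)$ whenever each $\sigma_v\lesssim\Theta'$, where $G_l*\Theta'=G_{k-1}$.

*Lower bound.* Let $\mu=G_l*\sigma$. By (4.5) with base $\sigma*\lambda$, we have $\mathcal E[\sigma]\ge\mathcal E[\sigma*G_k]$. For a fixed $\varepsilon\in(0,1/2]$ we can write
$$\Theta'=\varepsilon\,\sigma_v*G_k+(1-\varepsilon)\sigma_v'$$
with probability densities $\sigma_v'\le2\Theta'$. By convexity, $\mathcal E_{k-1}^\lambda$ is at most $\varepsilon^3\mathcal E[\sigma*G_k]$ plus seven other terms of total weight $1-\varepsilon^3$. Add the reflected inequality, and apply the upper bound to those seven terms. Since $\mathcal E^\lambda_{k-1}\ge\mathcal E^\lambda_l-\Gamma$, the lower bound follows. ∎

### 4.4. Changing the system

**Lemma 4.5.** *For a flow there are numbers $\mathfrak v_l\ge0$, with $\sum\mathfrak v_l\lesssim V\log N$, that have the following property. Let each $\nu_v$ be $G_{l+C}$ convolved with a probability measure. Then the operators $A_v$ of $\mathcal W_l$ have norms $O(1)$, and each of the six energies satisfies*
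$$\int_\Sigma|E(\mathcal W_l;\nu^p)-E(\mathcal W_{l-1};\nu^p)|\,dp\lesssim\mathfrak v_l .$$

*Proof.* For a dyadic interval $I$ of length $2^{-l}$ in the $v$th side of the cube, put $\mathfrak m_I=|I|\sup_I\nu_v(\cdot-p_v)$. Extend this additively to unions, and let $\mathfrak m_v$ be its value on the whole side. Then $\mathfrak m_v\lesssim1$ and $\int\mathfrak m_I\,dp_v\lesssim|I|$.

For $q\ge2$, the squared Schatten norm of a block matrix is at most the sum of the squared norms of its blocks. Hence
$$\|1_UA_v1_{U'}\|_q^2\lesssim\mathfrak m_U\mathfrak m_{U'}\max_{I,J}\|A_v^{IJ}\|_q^2,\qquad q=2,4. \tag{4.6}$$
We pass from $\mathcal W_{l-1}$ to $\mathcal W_l$ along linear paths, changing first the weights and then the kernels. Every intermediate system satisfies Definition 4.1(1) at scale $2^{-l}$, up to a constant. By (4.6), the operators have norms $O(1)$, we have $\|P_v\|_2^2\lesssim\Phi(T_v)\lesssim n$, and
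$$E\lesssim\log N\sum_{w\ne w'}\mathfrak m_w\mathfrak m_{w'} . \tag{4.7}$$
So we may take $\mathfrak v_0=\log N$.

*Deleting an interval $I$.* Differentiate $\Phi(T)$ or $\Phi(S)$, whichever has its argument linear in the weight concerned. The derivative consists of terms ${\rm tr}(PXX^*)$. Here $X$ is $A_v/\alpha_v$ or its adjoint, restricted to $I$, and $P$ is the corresponding gradient. Each term is at most
$$\min(\|P\|_2\|X\|_4^2,\|X\|_2^2)\lesssim n\,\mathfrak m_I\mathfrak m_{w'},$$
where $w'$ is the other end of the edge. The cost, after summing in $n$ and integrating, is $O(|I|\log N)$. The deleted intervals on each side are disjoint.

*Changing $A=A_1$ or $A_2$ by $\Delta$ on a square $I\times J$.* Taking adjoints if needed, assume that $T$ acts in the variable of $I$. Since $c_n/\alpha_1^2=n^{-1/2}$, the derivative of the energy is
$$2\,{\rm Re}\,{\rm tr}(1_I\mathbf P\,A1_J\,\Delta^*),\qquad\mathbf P=\sum_nn^{-1/2}P .$$
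By (4.6), $\|A1_J\|_4\|\Delta\|_4\lesssim\varsigma_v^2\mathfrak m_I^{1/2}\mathfrak m_J$. We claim that $\|1_I\mathbf P\|_2\lesssim\mathfrak m_I^{1/2}\log N$.

For $n\le N^4$, the operator $1_IP$ is a sum of at most two terms $1_IXX^*(1+T)^{-1}$, where $XX^*\le T$ is the contribution of one edge. Each has Hilbert–Schmidt norm at most
$$\min(\|1_IX\|_4\|X\|_4,\|1_IX\|_2)\lesssim(n\mathfrak m_I)^{1/2}.$$
For $n>N^4$ we have $T=nT^\circ$, where $T^\circ$ is independent of $n$ and ${\rm tr}(1_IT^\circ)\lesssim\mathfrak m_I$. The corresponding part of $\mathbf P$ is $\psi(T^\circ)$ with $0\le\psi(x)\lesssim\sqrt x$. This proves the claim.

The square therefore costs $O(\varsigma_v^2|I||J|\log N)$. ∎

For a large constant $C_2$, put
$$\Gamma_l^\lambda=\mathcal E_l^\lambda(\mathcal W_l)-\mathcal E_{l-1}^\lambda(\mathcal W_{l-1})+C_2\mathfrak v_l .$$
By Lemma 4.5 and telescoping,
$$\Gamma_l^\lambda\ge\mathfrak v_l+\mathcal E_l^\lambda(\mathcal W_l)-\mathcal E_{l-1}^\lambda(\mathcal W_l)\ge0,\qquad\sum_l\Gamma_l^\lambda\lesssim V\log N. \tag{4.8}$$
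Write $\Gamma^\lambda[k,l]=\sum_{k-C\le i\le l+C}\Gamma_i^\lambda$, where $C$ may increase from one occurrence to the next. We omit $\lambda$ when it is trivial.

**Corollary 4.6.** *Let $k\le l$.*

*(a) Let $\mu^0,\mu^1$ be $(k,l+2)$-admissible, with the same variances. For the system $\mathcal W_l$ and the densities $\nu^i=(\mu^i*\lambda)^p$,*
$$\int_\Sigma D_v\,dp\lesssim\int_\Sigma\mathsf J_v\,dp\lesssim\Gamma^\lambda[k,l].$$

*(b) If the measures in $\lambda$ are supported in $[-2^{-k},2^{-k}]$, then $\Gamma^\lambda[k,l]\lesssim\Gamma[k,l]$.*

*Proof.* Lemma 4.5 and telescoping give
$$\mathcal E^\lambda_{l+2}(\mathcal W_l)-\mathcal E^\lambda_{k-C_1}(\mathcal W_l)\lesssim\Gamma^\lambda[k,l].$$

For (a), $\int\mathsf J_v$ is at most the corresponding Jensen gap of $\mathcal E$. Add the reflected gap, which is nonnegative, and apply Lemma 4.4 to the three pairs of terms.

For (b), use Lemma 4.5 to write
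$$\sum_{k'<i\le l'}\Gamma_i^\lambda=\mathcal E_{l'}^\lambda(\mathcal W_{l'})-\mathcal E_{k'}^\lambda(\mathcal W_{l'})+O\Big(\sum_{k'<i\le l'}\mathfrak v_i\Big).$$
Add the same identity for $\check\lambda$. Then apply Lemma 4.4, with trivial base, to $G_{l'}*\lambda$ and $G_{k'}*\lambda$. ∎

## 5. Decomposition of the kernel

Fix a flow. We estimate three kinds of model kernel, and then decompose $\mathcal K_0$ into them.

### 5.1. Kernels with vanishing marginals

Let $\mathbf G_l$ be the image of $G_l\otimes G_l\otimes G_l$ in $\mathcal P$.

**Lemma 5.1.** *Let $k\le l$. Suppose that $B$ has vanishing marginals and that its spectrum avoids the origin. Suppose also that $B=\tilde B*\mathbf G_{l+2}$, where $\tilde B$ is bounded and continuous, $|\tilde B|\le\Omega(t)$, and $\int(1+2^k|t|)^5\,\Omega(t)\,dt\le1$. Then*
$$\Big|\int BF_l\Big|\lesssim\sum_{i\ge0}4^{-i}\,\Gamma[k-i,l].$$

*Proof.* The kernel $\tilde B$ also has vanishing marginals and spectrum away from the origin. Let $\mathcal I_v=2^k\int_{-\infty}^{y_v}dy_v$.

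As $\pi_1\tilde B=0$, the function $\mathcal I_1\tilde B$ has a majorant like $\Omega$, with one moment fewer. Its second marginal has zero derivative, so it is constant. This constant is zero, because the spectrum of $\mathcal I_1\tilde B$ still avoids the origin. So we may apply $\mathcal I_2$. The third marginal of the result is bounded and has zero second derivative, so it vanishes as well. Therefore
$$B'=\prod_v(1+\mathcal I_v)\tilde B$$
has a majorant $\Omega'(t)$ with $\int(1+2^k|t|)^2\,\Omega'\lesssim1$.

Let $\tau_1,\tau_2,\tau_3$ be independent exponential random variables of mean $2^{-k}$. Let $\vartheta_v$ denote the expected translate by $\tau_v$ in $y_v$. Then $(1-\vartheta_v)(1+\mathcal I_v)=1$, and so
$$\int BF_l=\mathbb E\int_{\mathbb R^3}B'(p)\int F_l(y)\prod_v\big(G_{l+2}(y_v-p_v)-G_{l+2}(y_v-p_v-\tau_v)\big)\,dy\,dp .$$
Fix $t=\gamma\cdot p$ and $\tau$ with $|t|+|\tau|\le2^{i-k}$. By Lemma 4.3 and Corollary 4.6(a), the absolute value of the inner integral has integral $\lesssim\Gamma[k-i,l]$ over the plane $\gamma\cdot p=t$. The set where $|t|+|\tau|\ge2^{i-1-k}$ has measure $O(4^{-i})$ with respect to $\Omega'(t)\,dt\,d\mathbb P$. ∎

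### 5.2. Modulation invariant paraproducts

Fix a Schwartz function $\varphi$ on $\mathcal P$ such that $\hat\varphi$ equals 1 near the origin and is supported in a small ball. Put $q_l=\varphi_{l+1}-\varphi_l$. Let $Q_l$ be convolution with $\pi_jq_l$, the index $j$ being understood. Then $\pi_j(\kappa*q_l)=Q_l\pi_j\kappa$.

Let $\eta_l=G_{l+1}(\cdot-2^{-l})-G_{l+1}$. For $m\in{\rm BMO}$, define
$$\Pi_l^3[m](y)=\int_\Sigma\tilde m_l(p_1-p_2)\,\eta_l(y_1-p_1)\,\eta_l(y_2-p_2)\,G_l(y_3-p_3)\,dp .$$
The first two marginals vanish. The third is a multiple of $\tilde m_l*\eta_l*\check\eta_l$. Since $\hat\eta_l$ has no zeros on the support of the multiplier of $Q_l$, we can choose $\tilde m_l$ so that this marginal equals $Q_lm$.

Then $\tilde m_l$ is a Littlewood–Paley piece of $m$. If $\|m\|_{\rm BMO}\le1$, it satisfies
$$|\tilde m_l|\lesssim1,\qquad\sum_{2^{-l}\le|I|}\int_I|\tilde m_l|^2\lesssim|I|. \tag{5.1}$$
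Moreover $|\Pi_l^3[m]|\lesssim\Omega_l$, with any power in place of 10, and the spectrum of $\Pi_l^3[m]$ avoids the origin. Define $\Pi^1_l$ and $\Pi^2_l$ cyclically.

**Lemma 5.2.** *$\sum_l\big|\int\Pi_l^j[m]\,F_l\big|\lesssim\|m\|_{\rm BMO}\,V\log N$.*

*Proof.* Let $j=3$ and $\|m\|_{\rm BMO}\le1$. Apply Lemma 4.3 with
$$\nu_1=\nu_2=\tfrac12\big(G_{l+1}(\cdot-2^{-l})+G_{l+1}\big),\qquad\nu_3=G_l,\qquad Z_3=1,$$
all translated by $p$. The $l$th term is bounded by a multiple of
$$\int_\Sigma\big(D_1+D_2+|\tilde m_l|^2D_3\big)\,dp. \tag{5.2}$$
The first two terms contribute $O(\Gamma[l,l])$. For the third, use $D_3\lesssim E_3$ and (4.7). For $l\ge0$, each product $\mathfrak m_w\mathfrak m_{w'}$ decays exponentially on $\Sigma$ away from a fixed point. By (5.1), the third terms sum to $O(\log N)$. ∎

The next lemma bounds the difference between a paraproduct and a distant translate of it. The bound involves only the energy spent on the scales in between.

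**Lemma 5.3.** *Suppose $\gamma_{j+1}\gamma_{j+2}<0$. If $k<l_1$ and $|\tau|\le2^{-k}$, then*
$$\sum_{k<l\le l_1}\Big|\int\big(\Pi_l^j[m](y)-\Pi_l^j[m](y-\tau e_j)\big)F_l(y)\,dy\Big|\lesssim\|m\|_{\rm BMO}\,\Gamma[k,l_1].$$

*Proof.* Again let $j=3$ and $\|m\|_{\rm BMO}\le1$. Let $\lambda^0$ be the trivial base, $\lambda^1=(\delta_0,\delta_0,\delta_\tau)$, and $\bar\lambda$ their average.

Take $\nu_1,\nu_2$ as before and $\nu_3=\frac12(G_l+G_l(\cdot-\tau))$. Lemma 4.3 again leads to (5.2). By Corollary 4.6(a) with base $\bar\lambda$, followed by part (b), the terms $D_1+D_2$ sum to $O(\Gamma[k,l_1])$.

Since $\nu_1,\nu_2\lesssim G_l$, we have $D_3\lesssim\mathsf J(4^{-l},p)$, where
$$\mathsf J(s,p)=\tfrac12E_3\big((G*\lambda^0)^p\big)+\tfrac12E_3\big((G*\lambda^1)^p\big)-E_3\big((G*\bar\lambda)^p\big).$$
Here $G$ has variance $s$, and the system is $\mathcal W_l$ when $4^{-l}\le s<4^{1-l}$.

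Let $H$ now be the sum of the three functions $H$ belonging to the three bases. By (4.5), (4.8) and Corollary 4.6(b),
$$\int_{4^{-l_1}}^{4^{-k}}\int_\Sigma H\,dp\,ds\lesssim\Gamma[k,l_1].$$
We have
$$2\partial_s\mathsf J=\Delta\mathsf J+O(H),\qquad|\partial_1\partial_2\mathsf J|\lesssim H,\qquad|\partial_3\mathsf J|\lesssim\sqrt{\mathsf JH}. \tag{5.3}$$
The first two follow from (4.3) and (4.4).

For the third, let $S^0,S^1,\bar S$ be the operators $S_3$ for the three bases. Put $R_i=(1+S^i)^{-1}$ and $\bar R=(1+\bar S)^{-1}$. Then
$$\partial_3\mathcal J(S^0,S^1)=\tfrac12\sum_i{\rm tr}\big((R_i^{-1/2}\bar RR_i^{-1/2}-1)\,R_i^{1/2}(\partial_3S^i)R_i^{1/2}\big).$$
The first factor has the same eigenvalues as $\bar R^{1/2}(S^i-\bar S)\bar R^{1/2}$. By (4.1), its squared Hilbert–Schmidt norm is $\lesssim\mathcal J(S^0,S^1)$. The squared norm of the second factor is $\Phi''_{S^i}[\partial_3S^i]$. Cauchy–Schwarz in $n$ completes the proof of (5.3).

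Put $a_i=\gamma_i/\gamma_3$, so that $a_1+a_2=-1$. The vector field $X=\partial_1-a_1\partial_3$ is tangent to $\Sigma$, and $X(p_1-p_2)=1$. Modulo $\partial_1+\partial_2+\partial_3$, we have $\partial_1\equiv X+a_1\partial_3$ and $\partial_2\equiv-X+a_2\partial_3$. Therefore
$$\tfrac12\Delta\equiv-c_*X^2+c'X\partial_3+c''\partial_1\partial_2,\qquad c_*=-\frac1{a_1a_2}>0 .$$
The field $\partial_1+\partial_2+\partial_3$ is tangent to $\Sigma$ and annihilates $p_1-p_2$. So for every smooth $w=w(p_1-p_2)$ with bounded derivatives, integration by parts and (5.3) give
$$\int_\Sigma w\,\partial_s\mathsf J=-c_*\int_\Sigma w''\mathsf J+O\Big(\int_\Sigma|w'|\sqrt{\mathsf JH}+|w|H\Big). \tag{5.4}$$

Let $w(s,\cdot)$ vanish for $s<4^{-l_1}$. Let it jump by $|\tilde m_l|^2$ at $s=4^{-l}$ for $k<l\le l_1$, and solve $\partial_sw=c_*w''$ at all other times. All contributions to $w(s,\cdot)$, except possibly one, have been averaged against a Gaussian of variance comparable to $s$. So (5.1) gives $0\le w\le C_3$.

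Put $\tilde w=2C_3w-w^2/2$. Between the jumps, $\partial_s\tilde w-c_*\tilde w''=c_*|w'|^2$ and $|\tilde w'|\lesssim|w'|$. By (5.4),
$$\frac d{ds}\int_\Sigma\tilde w\,\mathsf J\ge\int_\Sigma\big(c_*|w'|^2\mathsf J-C|w'|\sqrt{\mathsf JH}-CH\big)\ge-C\int_\Sigma H .$$
At $s=4^{-l}$, by Lemma 4.5, the integral $\int\tilde w\,\mathsf J$ jumps by at least
$$C_3\int_\Sigma|\tilde m_l|^2\,\mathsf J(4^{-l},\cdot)-C\mathfrak v_{l+1}.$$
At $s=4^{-k}$ it is $O(\Gamma[k,k])$, by Corollary 4.6(a). Integrating in $s$ gives
$$\sum_{k<l\le l_1}\int_\Sigma|\tilde m_l|^2\,\mathsf J(4^{-l},\cdot)\lesssim\Gamma[k,l_1].\qquad∎$$

### 5.3. Proof of Proposition 4.2

**Step 1: smoothing.** By Lemma 3.1,
$$\Big|\sum_{0\le i<l}(K_i-\mathcal K_0*q_i)\Big|\lesssim\Omega_0+\Omega_l+\sum_{0\le k<l}\omega(2^{k-l})\Omega_k .$$
Summing by parts, we may replace $K_l$ by $\mathcal K_0*q_l$, at a cost of $O(\mathcal R)$.

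**Step 2: the rough pieces.** Let $M$ run over the powers of two from a large constant $M_0$ on, and put $\omega_M=\omega(2^{-M})$. The Dini condition gives $\sum_MM\omega_M<\infty$. For $k\ge0$, let
$$\kappa=\kappa_{k,M}=K_k*(\varphi_{k+2M}-\varphi_{k+M}),\qquad\text{so that }|\kappa|\lesssim\omega_M\Omega_k .$$
Then $\kappa*q_l=0$ unless $l_0\le l\le l_1$, where $l_0=k+M-C>k$ and $l_1=k+2M+C$.

Since $\gamma_1+\gamma_2+\gamma_3=0$, exactly one index $j_0$ fails the hypothesis of Lemma 5.3. Let $\mathfrak d$ be the measure on the line $t=0$ with $\pi_{j_0}\mathfrak d=\pi_{j_0}\kappa$. Its density is $O(\omega_M)$. Put $m^j=\pi_j(\kappa-\mathfrak d)$. Then $m^{j_0}=0$ and $\|m^j\|_\infty\lesssim\omega_M$.

Let $\vartheta$ be a smooth probability density adapted to $[-2^{-k},2^{-k}]$ and supported there. Let $*_j$ denote convolution in $y_j$. For $l_0\le l\le l_1$ write $\kappa*q_l=B_l+B_l'+B_l''$, where
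$$B_l=(\kappa-\mathfrak d)*q_l-\sum_{j\ne j_0}\vartheta*_j\Pi_l^j[m^j],$$
$$B_l'=\sum_{j\ne j_0}\big(\vartheta*_j\Pi_l^j[m^j]-\Pi_l^j[m^j]\big),$$
$$B_l''=\mathfrak d*q_l+\sum_{j\ne j_0}\Pi_l^j[m^j].$$
The marginals of $B_l$ and of $B_l'$ vanish. By Lemma 5.3,
$$\sum_l\Big|\int B_l'F_l\Big|\lesssim\omega_M\Gamma[k,l_1].$$

To treat $B_l$, observe that
$$\vartheta*_j\Pi_l^j[m^j]=Q_lm^j(u_j)\,\vartheta(t/\gamma_j)+O(2^{k-l}\omega_M\Omega_k).$$
The main terms telescope in $l$, and the errors are summable. Hence
$$\Big|\sum_{l_0\le i<l}B_i\Big|\lesssim\omega_M(\Omega_k+\Omega_{l_0}+\Omega_l). \tag{5.5}$$
Summing by parts, we may replace $\sum_l\int B_lF_l$ by $\int BF_{l_1}$, where $B=\sum_lB_l$. The cost is $O(\omega_M\sum_{l_0\le l\le l_1}r_l)$.

Now divide the Fourier transform of $B$ by that of $\mathbf G_{l_1+2}$. This only replaces $\varphi_l$, $\eta_l$ and $G_l$ by Schwartz functions of the same scale, with uniform bounds. So (5.5) persists, and Lemma 5.1 gives
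$$\Big|\int BF_{l_1}\Big|\lesssim\omega_M\sum_{i\ge0}4^{-i}\Gamma[k-i,l_1].$$

We sum these bounds over $k$. A given index lies in $O(M+i)$ of the ranges $[k-i,l_1]$. By (4.8), all the kernels $B_l$ and $B_l'$ together contribute
$$\lesssim\sum_MM\omega_M\,(V\log N+\mathcal R).$$

**Step 3: the smooth remainder.** What remains of $\mathcal K_0*q_l$ is
$$\Xi_l=\mathcal K_l*q_l+\sum_{0\le k<l}K_k*\varphi_{k+M_0}*q_l+\sum_{k,M}B_l'' .$$
The middle sum has $O(1)$ nonzero terms. For each $M$, the last sum has $O(M)$ terms, each of size $O(\omega_M\Omega_l)$.

Since we subtracted only kernels with vanishing marginals, $\pi_j\Xi_l=Q_l\pi_j\mathcal K_0$. By Lemma 3.1, a constant multiple of
$$\Xi_l-\sum_j\Pi_l^j[\pi_j\mathcal K_0]$$
therefore satisfies the hypotheses of Lemma 5.1 with $k=l$. That lemma, (4.8) and Lemma 5.2 bound the remaining contribution by $O(V\log N)$. ∎

## 6. The estimate on trees

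We now prove Proposition 3.2. By dilation we may take $\ell=1$. Fix a small $\epsilon>0$; constants may depend on it. Let $N=C_\epsilon/(ab)$, with $C_\epsilon$ so large that $L=N^\epsilon\ge4$. We shall obtain the bound $L^3(\log N)^8\,ab$, which is enough. Put
$$r_*=\lceil5/\epsilon\rceil,\qquad\theta_m=N^{-5\cdot4^m}\quad(0\le m\le2r_*+1).$$

### 6.1. Spread functions

A *rectangle* is a triple $\mathsf R=(I,X,Y)$, where $I$ is a dyadic interval, $X\subset I+[0,|I|]$ and $Y\subset[0,|I|]$. Put
$$\nu_{\mathsf R}(u)=|I|^{-1}|\{y\in Y:u+y\in X\}|\in[0,1].$$
A function $\phi\ge0$ is *$(d,\theta)$-spread on $I$* if every rectangle $(I,X,Y)$ with $|X|,|Y|\ge\theta|I|$ satisfies
$$\int_X\int_Y(\phi1_I)(x-y)\,dy\,dx\le d|X||Y| .$$

**Lemma 6.1.** *Let $0\le\phi\le1$ be $(d,\theta)$-spread on every dyadic interval of length $2^{-l}$. Let $I,J$ be two such intervals. Let $X\subset I$ and $Y\subset J$ have relative measures at most $\xi$ and $\xi'$, where $\xi,\xi'\le1$ and $\theta\le\min(d,1)\xi\xi'$. For the kernel $\phi(x-y)$ and the weights $1_X/\xi$ and $1_Y/\xi'$, we have $\|A^{IJ}\|_4\lesssim d$ and $\|A^{IJ}\|_2\le1$.*

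*Proof.* Normalize $|I|=1$, and let $A=\phi(x-y)1_X(x)1_Y(y)$ act on the unweighted spaces. By translating sets, enlarging them if necessary, and applying the layer cake formula, we get for $u,v\ge0$
$$\iint A\,u\otimes v\lesssim d\,(\|u\|_1+\theta\|u\|_\infty)(\|v\|_1+\theta\|v\|_\infty).$$
It follows that $AA^*A(x,y)\lesssim d\,u(x)v(y)$, where
$$u(x)=\theta+\int A(x,y')\,dy',\qquad v(y)=\theta+\int A(x',y)\,dx'.$$
These functions are bounded by 2, and their integrals over $I$ and $J$ are $O(d\xi\xi')$. A second application gives
$$\|A\|_4^4=\iint A\cdot AA^*A\lesssim d^4(\xi\xi')^2 .$$
Also $\|A\|_2^2\le\xi\xi'$. The weights divide both norms by $(\xi\xi')^{1/2}$. ∎

### 6.2. Decomposition of a pair

A sequence of functions $\phi_l$ *changes* on a dyadic interval of length $2^{-l}$ if $\phi_l\ne\phi_{l-1}$ there. We call the sequence *$m$-structured*, relative to $a$ and $\mathcal T$, if it is a finite sum $\phi_l=\sum_{\mathsf R}\nu_{\mathsf R}\phi_l^{\mathsf R}$ and the following hold for some $d\ge N^{-5}$.

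- **(S1)** Each $\mathsf R=(I,X,Y)$ has $|X|,|Y|\ge\theta_m|I|$, and $\sum_{\mathsf R}d|X||Y|/|I|\lesssim a$.
- **(S2)** We have $0\le\phi_l^{\mathsf R}\le1$. This function vanishes if $2^{-l}>|I|$, and is supported in $I\cap U_l(\mathcal T)$. It is $(Ld,\theta_{m+1})$-spread on every dyadic interval of length $2^{-l}$.
- **(S3)** For each dyadic $J$, the subintervals of $J$ on which $\phi^{\mathsf R}$ changes have total length $\lesssim L|J|$.

**Lemma 6.2.** *We can write $f_l=f_l^{\rm s}+\sum_\iota f_l^\iota$, with $O(1)$ nonnegative terms, in such a way that:*

*(a) each $f^\iota$ is $m$-structured for all but at most $r_*$ values of $m\in\{0,\dots,2r_*\}$;*

*(b) $f^{\rm s}$ is the sum of the sequences of finitely many $a_*$-pairs, where $a_*\le N^{-4}$. Their trees are disjoint subfamilies of $\mathcal T$, and their tops have total length $\lesssim a/a_*$.*

*Proof.* Let $a_n=(2/L)^na$, and let $n_*=O(1)$ be the first $n$ with $a_n\le N^{-4}$. Then $a_n\ge N^{-5}$ for $n\le n_*$. We describe one step, applied to an $a_n$-pair $(\phi,\mathcal S)$ with $n<n_*$.

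*Selection.* For each $1\le r\le r_*$ and each $m$, run the following procedure with $d=a_nL^r$. Start with $\sigma=1$, and visit the intervals $I\in\mathcal S$ in order of decreasing length. As long as $\phi\sigma$ is not $(d,\theta_m)$-spread on $I$, select a violating rectangle $\mathsf R=(I,X,Y)$ and replace $\sigma$ by $\sigma(1-1_I\nu_{\mathsf R})$.

Each selection lowers $\int\phi\sigma$ by more than $d|X||Y|/|I|$. So the procedure terminates, and
$$\sum_{\mathsf R}d|X||Y|/|I|\le a_n|I_{\mathcal S}|,$$
where $I_{\mathcal S}$ is the top of $\mathcal S$. Nothing is selected when $r=r_*$, since then $d\ge1$.

For $r=0$, select only the largest rectangle with $I=I_{\mathcal S}$. It has $\nu_{\mathsf R}=1$ on $I$, and satisfies the same bound up to a factor 2.

Let $\sigma_l^{r,m}$ be the value of $\sigma$ after the length $2^{-l}$ has been treated. It decreases with $l$, and
$$1-\sigma_l^{r,m}=\sum_{\mathsf R:\ |I|\ge2^{-l}}\psi_{\mathsf R}\nu_{\mathsf R},\qquad0\le\psi_{\mathsf R}\le1_I. \tag{6.1}$$

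*Stopping intervals.* Put $\Delta_l=\sum_{r,m}(1-\sigma_l^{r,m})$. This is $O(1)$ and increases with $l$. The first stopping interval is $I_{\mathcal S}$. Given a stopping interval $J$ of length $2^{-k}$, the next ones are the maximal $I\in\mathcal S$ inside $J$ such that
$$\langle\phi(\Delta_l-\Delta_k)\rangle_I>a_n/L,\qquad\text{where }|I|=2^{-l}.$$
Let $\mathcal S_J$ be the tree of those members of $\mathcal S$ whose smallest stopping ancestor is $J$.

The differences $\Delta_l-\Delta_k$ telescope at each point. So for every $J'\in\mathcal S$, the stopping intervals inside $J'$ have total length
$$\lesssim|J'|+(L/a_n)\int_{J'}\phi\lesssim L|J'|. \tag{6.2}$$

*Splitting.* Let $J$ be a stopping interval of length $2^{-k}$. For $u\in J$, let $l^*(u)$ be the largest $l$ with $u\in U_l(\mathcal S_J)$. For each set $\mathcal Z$ of indices $(r,m)$, define
$$\phi^{J,\mathcal Z}=\phi1_J\prod_{(r,m)\in\mathcal Z}(1-\sigma_k^{r,m})\prod_{(r,m)\notin\mathcal Z}\sigma_{l^*}^{r,m},\qquad\phi^J=\phi1_J-\sum_{\mathcal Z}\phi^{J,\mathcal Z}.$$
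On $J$ we have
$$0\le\phi^J=\phi\Big(1-\prod_{r,m}(1-\sigma_k^{r,m}+\sigma_{l^*}^{r,m})\Big)\le\phi\,(\Delta_{l^*}-\Delta_k).$$
Every member of $\mathcal S_J$ is partitioned by intervals that are not in $\mathcal S_J$ but whose parents are. On each of these, $2^{-l^*}$ is the length of the parent. So the average of $\phi^J$ there is at most $2a_n/L$. Thus $(\phi^J,\mathcal S_J)$ is an $a_{n+1}$-pair.

*Iteration.* Start from $(f,\mathcal T)$ and repeat the step on the new pairs. By (6.2), the tops in generation $n$ have total length $\lesssim L^n\lesssim a/a_n$. Generation $n_*$ gives $f^{\rm s}$. The other terms are
$$f_l^{n,\mathcal Z}=\sum_{\mathcal S}\sum_J\phi^{J,\mathcal Z}1_{U_l(\mathcal S_J)},$$
where $\mathcal S$ runs over generation $n<n_*$.

Such a term vanishes unless $\mathcal Z$ contains every $(0,m)$ and no $(r_*,m)$. Let $r(m)$ be the largest $r$ such that $(r,m')\in\mathcal Z$ for some $m'\le m$. This is nondecreasing in $m$, so $r(m+1)=r(m)$ for all but at most $r_*$ values of $m$.

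Fix such an $m$, and put $r=r(m)$ and $d=a_nL^r$. Then $(r,m')\in\mathcal Z$ for some $m'\le m$, while $(r+1,m+1)\notin\mathcal Z$. Expand the factor $1-\sigma_k^{r,m'}$ by (6.1). This produces the required sum over rectangles, and (S1) holds.

The coefficient $\phi_l^{\mathsf R}$ is at most $\phi\sigma_l^{r+1,m+1}$ on $U_l(\mathcal S)$, because $l\le l^*$. This gives (S2).

The coefficient changes only on stopping intervals, and on the disjoint intervals outside $\mathcal S$ whose parents are in $\mathcal S$. So (6.2) gives (S3). ∎

### 6.3. Proof of Proposition 3.2

Apply Lemma 6.2 to $f$ and to $g$.

**Step 1: an exceptional set.** For a rectangle in an $m$-structured representation, let $Y^+=[-|I|,2|I|]$ and
$$w_{\mathsf R}(u)=\frac1{|I|}\int(1_{CI}\,\mathcal M\mathcal M1_X)(u+y)\,(1_Y+\theta_m1_{Y^+})(y)\,dy .$$
Hölder's inequality and the maximal theorem, with exponent $1+1/\log N$, give
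$$\|w_{\mathsf R}\|_1\lesssim(\log N)^2|X||Y|/|I|.$$
Let $w_f$ be the sum of the functions $d\,w_{\mathsf R}$ over all the representations obtained for $f$, and define $w_g$ likewise. By (S1),
$$\|w_f\|_1\lesssim a(\log N)^2,\qquad\|w_g\|_1\lesssim b(\log N)^2 .$$

Put $\mathsf G=\{w_f\le C_4\|w_f\|_1\}$. The maximal $I\in\mathcal T$ with $|I\cap\mathsf G|<|I|/2$ have total length at most $2/C_4$. The subtree below each of them interacts with only $O(1)$ subtrees of $\mathcal T'$ having a top of the same length. We argue by induction on the number of scales in $\mathcal T$. For $C_4$ large, these subtrees then contribute at most half of the bound to be proved.

Remove these subtrees from $\mathcal T$ and from all the pieces of $f$. The conclusions of Lemma 6.2 persist, and now
$$|I\cap\mathsf G|\ge|I|/2\qquad\text{for all }I\in\mathcal T. \tag{6.3}$$

**Step 2: the small parts.** We estimate the terms $(f^{\rm s},g)$, $(f,g^{\rm s})$ and $(f^{\rm s},g^{\rm s})$. Write the integral over $\mathcal P$ as an integral over $\mathbb R^3$ with $y_3\in[0,1)$. It involves $O(1)$ unit cubes. As weights we take the indicators of their sides, deleted after the last scale.

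On squares of side $2^{-l}$, the kernel $f_l^{\rm s}(y_2-y_3)$ has operator norm $O(a_*)$ by Schur's test, and Hilbert–Schmidt norm $O(a_*^{1/2})$. So its $\|\cdot\|_4$ norm is $O(a_*^{3/4})$. It changes on squares of total area $O(1/a_*)$.

Thus $A_1=c\,a_*^{-1/4}f_l^{\rm s}$, $A_2=c\,g_l$ and $A_3=h$ form a flow with $\varsigma_1=a_*^{1/2}$, $\varsigma_2=1$, $V=O(1)$, and 2 in place of $N$. The averages of $f_l^{\rm s}$ and $g_l$ at scale $2^{-l}$ are at most $a$ and $b$. This controls the term $\mathcal R$, and Proposition 4.2 gives
$$\Big|\sum_l\Lambda_l(f_l^{\rm s},g_l,h)\Big|\lesssim a_*^{1/4}+b\sum_l\|f_l^{\rm s}-f_{l-1}^{\rm s}\|_1+a\sum_l\|g_l-g_{l-1}\|_1\lesssim ab .$$
The other two terms are treated in the same way.

**Step 3: two structured parts.** Two sequences $f^\iota$ and $g^{\iota'}$ are $m$-structured for a common $m$, with densities $d$ and $d'$, say. Write $\theta=\theta_m$. We claim that, for their rectangles $\mathsf R=(I,X,Y)$ and $\mathsf R'=(I',X',Y')$,
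$$\Big|\sum_l\Lambda_l(\nu_{\mathsf R}\phi_l^{\mathsf R},\nu_{\mathsf R'}\phi_l^{\mathsf R'},h)\Big|\lesssim L^3(\log N)^4\,dd'\int_{\mathsf G}w_{\mathsf R}(u)\,w_{\mathsf R'}(\varrho u)\,du. \tag{6.4}$$
Summing (6.4) gives
$$L^3(\log N)^4\,\|w_f\|_1\|w_g\|_1\lesssim L^3(\log N)^8\,ab,$$
as required. It remains to prove (6.4).

By the definition of $\nu_{\mathsf R}$ and $\nu_{\mathsf R'}$, the sum in (6.4) equals
$$\frac1{|I||I'|}\int d\tau\sum_l\int_{\mathbb R^3}K_l\,\phi_l^{\mathsf R}(y_2-y_3)\,\phi_l^{\mathsf R'}(y_1-y_3)\,h(y_1-y_2)\prod_v1_{X_v}(y_v)\,dy,$$
where $X_1=X'+\tau$, $X_2=X$ and $X_3=Y\cap(Y'+\tau)$. Fix $\tau$. Only the scales $l\ge k$ occur, where $2^{-k}=\min(|I|,|I'|)$.

Consider the largest average of $1_{X_v}$ over a dyadic interval containing $y_v$ with length in $[2^{-l},2^{-k}]$. Let $\xi_v^l(y_v)$ be the maximum of this number and $\theta$ when $v=1,2$. When $v=3$, use $\theta^2$ instead of $\theta$. Split the sum according to the conditions
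$$\xi_v/2<\xi_v^l(y_v)\le\xi_v,\qquad v=1,2,3,$$
where the $\xi_v$ are powers of two. There are $O((\log N)^3)$ choices. Fix one.

The $v$th condition holds for an interval of values of $l$, beginning at some $k_v(y_v)$. The function $k_v$ is constant on the dyadic interval of length $2^{-k_v(y_v)}$ containing $y_v$. These *starting intervals* are pairwise disjoint. Hence the dyadic cubes $Q\ni y$ of side $\ell(Q)=2^{-\max_vk_v(y_v)}$ are pairwise disjoint, and only the scales $2^{-l}\le\ell(Q)$ occur on $Q$.

Keep only those cubes $Q=Q_1\times Q_2\times Q_3$ on which some integrand is nonzero. Each lies within distance $O(\ell(Q))$ of $\Sigma$.

*The contribution of one cube.* Rescale $Q$ to a unit cube, and take
$$\rho_v^l=\xi_v^{-1}1_{X_v\cap Q_v}1_{\{\xi_v^l\le\xi_v\}},\qquad A_1=\frac{c\,\phi_l^{\mathsf R}}{Ld},\qquad A_2=\frac{c\,\phi_l^{\mathsf R'}}{Ld'},\qquad A_3=h .$$
Again the weights are deleted after the last scale. Since $\theta_{m+1}\le N^{-5}\theta^3$, Lemma 6.1 applies. Together with (S2) and (S3), it shows that this is a flow with $\varsigma_1=\varsigma_2=1$, $V\lesssim L$, and $N^5$ in place of $N$.

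By Hölder's inequality for Schatten norms, $|F_l|$ and $|F_{l-1}|$ have averages $O(1)$ on dyadic cubes of side $2^{-l}$. For $l\geq1$ they differ only over changed squares and deleted intervals. So $\mathcal R\lesssim L$. By Proposition 4.2, the cube $Q$ contributes
$$\lesssim L^3\log N\;dd'\,\xi_1\xi_2\xi_3\,\ell(Q)^2. \tag{6.5}$$

*Summation over the cubes.* Let $\hat Q\supset Q$ be the dyadic cube whose third side is a starting interval. Among the $Q$ inside a given $\hat Q$, the side length is determined by $(y_1,y_2)$. So the squares $Q_1\times Q_2$ are equal or disjoint. Each occurs $O(1)$ times, because $Q$ is close to $\Sigma$.

For $v=1,2$ we have $\xi_v\lesssim\mathcal M1_{X_v}$ on $Q_v$; when $\xi_v\approx\theta$ this uses (S1). Therefore
$$\xi_1\xi_2\sum_{Q\subset\hat Q}\ell(Q)^2\lesssim\prod_{v=1,2}\int_{\hat Q_v}\mathcal M1_{X_v}\lesssim\ell(\hat Q)^2\prod_{v=1,2}\inf_{C\hat Q_v}\mathcal M\mathcal M1_{X_v}.$$
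Moreover $\xi_3\lesssim\langle1_{X_3}+\theta^2\rangle_{\hat Q_3}$.

Some $\phi_l^{\mathsf R}$ with $2^{-l}\le\ell(\hat Q)$ is nonzero at a point of $\hat Q_2-\hat Q_3$. So this set meets a member of $\mathcal T$ of length $\ell(\hat Q)$. By (6.3), for every $y_3\in\hat Q_3$, the set of $y_2\in5\hat Q_2$ with $y_2-y_3\in\mathsf G$ has measure at least $\ell(\hat Q)/2$. For these $y_2$, the point $y_1=y_3+\varrho(y_2-y_3)$ lies in $C\hat Q_1$. Consequently $\xi_1\xi_2\xi_3\sum_{Q\subset\hat Q}\ell(Q)^2$ is at most a constant times
$$\int_{\hat Q_3}\int_{5\hat Q_2}1_{\mathsf G}(y_2-y_3)\,\mathcal M\mathcal M1_{X_1}(y_1)\,\mathcal M\mathcal M1_{X_2}(y_2)\,(1_{X_3}(y_3)+\theta^2)\,dy_2\,dy_3 .$$

The sets $5\hat Q_2\times\hat Q_3$ have bounded overlap. On them we have $y_2\in CI$, $y_1-\tau\in CI'$, and
$$1_{X_3}(y_3)+\theta^2\le(1_Y+\theta1_{Y^+})(y_3)\,(1_{Y'}+\theta1_{Y'^+})(y_3-\tau).$$
Sum over $\hat Q$, integrate in $\tau$, and divide by $|I||I'|$. In the variables $u=y_2-y_3$, $y_3$ and $y_3-\tau$, the result is at most a constant times $\int_{\mathsf G}w_{\mathsf R}(u)w_{\mathsf R'}(\varrho u)\,du$.

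Combining this with (6.5), and summing over the $O((\log N)^3)$ choices of the $\xi_v$, proves (6.4). This completes the proof of Proposition 3.2, and of Theorem 2.2. ∎
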